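\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}
\allowdisplaybreaks[1]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}{Problem}
\newtheorem{condition}{Condition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LF}{\mathcal{L}}
\newcommand{\df}{\dot f}

\title[Noncompact self-shrinkers of fully nonlinear flows]
{The classification of noncompact self-shrinkers of fully nonlinear curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Huisken--Colding--Minicozzi classification of mean convex self-shrinkers to fully nonlinear flows. If the speed is homogeneous of degree $1$, Lipschitz, and concave or convex, then every properly embedded admissible self-shrinker is a round sphere or a round cylinder. No convexity and no curvature bound are assumed. The Lipschitz condition cannot be dropped: for $n/2\le k\le n-20$ we construct complete, asymptotically conical, $k$-convex self-shrinkers of the flow by $\sigma_k^{1/k}$ in $\R^{n+1}$. We also prove that complete convex self-shrinkers of flows by powers $\alpha\ge1$ of inverse concave speeds are round spheres or cylinders.
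\end{abstract}

\maketitle

\section{Introduction}

Huisken \cite{H90} showed that Type I singularities of the mean curvature flow are modelled on \emph{self-shrinkers}, the hypersurfaces $X:M^n\to\R^{n+1}$ with
\[
H=\langle X,\nu\rangle .
\]
He also proved that for $n\ge2$ the only closed mean convex self-shrinker is the sphere. Singularity models are usually noncompact, and in \cite{H93} he classified the complete mean convex ones with bounded curvature and polynomial volume growth. Colding and Minicozzi removed the curvature bound, an essential step in their theory of generic singularities. As polynomial volume growth of a complete self-shrinker is equivalent to properness \cite{CZ}, the result reads as follows.

\begin{thm}[\cite{H93,CM}]\label{thm:CM}
A properly embedded self-shrinker in $\R^{n+1}$ with $H>0$ is a cylinder $\mathbb S^k(\sqrt k)\times\R^{n-k}$ with $1\le k\le n$.
\end{thm}

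\subsection{Flows by speeds of degree one}
Let $F=f(\kappa_1,\ldots,\kappa_n)$ be a function of the principal curvatures. A hypersurface shrinks homothetically under the flow $\partial_tX=-F\nu$ if it satisfies
\begin{equation}\label{eq:ss}
F=\langle X,\nu\rangle .
\end{equation}
We write $\Gamma_+$ for the positive cone of $\R^n$ and $\df^i=\partial f/\partial\kappa_i$, and we make the usual assumptions.

\begin{condition}\label{c1}
The function $f$ is defined on an open, convex, symmetric cone $\Gamma\supset\Gamma_+$. It is smooth, symmetric, positive and homogeneous of degree $1$, and $\df^i>0$ for each $i$.
\end{condition}

Hypersurfaces are smooth, connected and without boundary, and $n\ge2$. A hypersurface is \emph{admissible} if its principal curvatures lie in $\Gamma$ at every point. For $F=H$ on the cone $\{H>0\}$ this is strict mean convexity.

McCoy \cite{Mc} extended Huisken's theorem on closed self-shrinkers to concave and to convex speeds. Less is known in the noncompact case. Lynch \cite{Ly} classified convex ancient solutions with Type I curvature growth for a class of concave or convex speeds. Alencar, Bessa and Silva Neto \cite{ABS} proved gap theorems for complete self-shrinkers of the flows by the elementary symmetric functions $\sigma_k$, under bounds on the curvature. Tavares and Zhou \cite{TZ} studied the volume growth of self-shrinkers of the flow by $\sigma_k/\sigma_{k-1}$.

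The proof of Theorem \ref{thm:CM} integrates by parts against a Gaussian weight. For a general speed the linearized operator has no such divergence structure, and to our knowledge the following problem has remained open.

\begin{prob}\label{prob}
Does Theorem \ref{thm:CM} hold for admissible solutions of \eqref{eq:ss} when $f$ is concave or convex?
\end{prob}

We show that the answer is yes under the next condition, and no in general.

\begin{condition}\label{c2}
The function $f$ is concave or convex, and $\sum_i\df^i\le\Lambda$ on $\Gamma$ for some constant $\Lambda$. (The last inequality says that $f$ is Lipschitz.)
\end{condition}

\begin{thm}\label{thm:A}
Let $f$ satisfy Conditions \ref{c1} and \ref{c2}, and let $X:M^n\to\R^{n+1}$ be a proper admissible immersion satisfying \eqref{eq:ss}. Then, up to a rotation, $X(M)$ is one of the following:
\begin{itemize}
\item[(i)] $\mathbb S^k(r_k)\times\R^{n-k}$ with $1\le k\le n$, where $r_k^2=f(1,\ldots,1,0,\ldots,0)$ with $k$ entries equal to $1$;
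\item[(ii)] $\gamma\times\R^{n-1}$, where $\gamma$ is a dilate of a closed Abresch--Langer curve.
\end{itemize}
If $X$ is an embedding, then {\rm(i)} holds.
\end{thm}

\begin{rem}
(i) Condition \ref{c2} holds for every convex $f$ satisfying Condition \ref{c1}, with $\Lambda=f(1,\ldots,1)$. It holds for the quotients $\sigma_k/\sigma_{k-1}$ on the G\aa rding cone $\Gamma_k$, with $\Lambda=n-k+1$. It also holds, with $\Lambda=2$, for the speed $(\sum_{i<j}(\kappa_i+\kappa_j)^{-1})^{-1}$ of Brendle and Huisken \cite{BH}. Uniform ellipticity is not required.

(ii) The bound on $\sum_i\df^i$ is only used at the points of $M$.

(iii) For $F=H$ we obtain a proof of Theorem \ref{thm:CM} by the maximum principle alone.
\end{rem}

The speeds $\sigma_k^{1/k}$, $k\ge2$, are concave but not Lipschitz. Conical self-shrinking ends for flows by $\sigma_k$ were constructed in \cite{ABaS}. The next theorem gives complete examples in degree one, and shows that even Huisken's version of Theorem \ref{thm:CM}, with bounded curvature, fails for these speeds.

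\begin{thm}\label{thm:B}
Let $n/2\le k\le n-20$. There is a properly embedded hypersurface in $\R^{n+1}$ with principal curvatures in $\Gamma_k$ which satisfies
\[
\sigma_k^{1/k}=\langle X,\nu\rangle>0
\]
and is not convex. It has bounded curvature and is asymptotic to a cone over $\mathbb S^{n-2}\times\mathbb S^1$.
\end{thm}

We have not optimized the range of $k$. In particular, we do not decide the case $k=2$.

\subsection{Convex self-shrinkers of flows by powers of the speed}
For the flow $\partial_tX=-F^\alpha\nu$ with $\alpha>0$, the equation is
\begin{equation}\label{eq:ssa}
F^\alpha=\langle X,\nu\rangle .
\end{equation}
If $\alpha\neq1$, even closed admissible solutions need not be round \cite{N1,N2}. Recall that $f$ is \emph{inverse concave} if $f(x_1^{-1},\ldots,x_n^{-1})^{-1}$ is concave on $\Gamma_+$. Convex speeds and the functions $(\sigma_k/\sigma_l)^{1/(k-l)}$ have this property \cite{A07}. Brendle, Choi and Daskalopoulos \cite{BCD} classified the closed strictly convex solutions for powers $\alpha\ge\frac1{n+2}$ of the Gauss curvature. The following theorem is due to McCoy for $\alpha=1$ and to Gao, Li and Wang for $\alpha>1$.

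\begin{thm}[\cite{Mc,GLW}]\label{thm:GLW}
Let $f$ satisfy Condition \ref{c1} on $\Gamma_+$ and be inverse concave. If $\alpha\ge1$, then every closed strictly convex solution of \eqref{eq:ssa} is a round sphere.
\end{thm}

We remove the compactness and the strictness, again without any bound on the curvature.

\begin{thm}\label{thm:C}
Let $f$ satisfy Condition \ref{c1} and let $\alpha>0$. Let $K\subset\R^{n+1}$ be a closed convex set whose boundary $M$ is a smooth admissible solution of \eqref{eq:ssa}, with $\nu$ the outward normal.
\begin{itemize}
\item[(i)] Up to a rotation, $K=K_0\times\R^{n-k}$, where $1\le k\le n$ and $K_0\subset\R^{k+1}$ is compact.
\item[(ii)] If $\alpha\ge1$ and $f$ is inverse concave, then $K_0$ is a ball centred at the origin.
\end{itemize}
\end{thm}

In particular, the phenomenon of Theorem \ref{thm:B} does not occur among convex hypersurfaces.

\subsection{Outline of the proofs and organization of the paper}
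Section \ref{sec2} contains the basic equations, and an inequality for an extreme principal curvature $\lambda$ which rests on a lemma from \cite{BCD}. Theorem \ref{thm:A} is proved in Section \ref{sec3}. A barrier first gives $F\ge c/|X|$. We then use the test function
\[
\frac{\lambda\,(t-|X|^2)^4}{F^{1-\beta}-\delta},\qquad \beta\sim t^{-1},\quad\delta\sim t^{-1/2},
\]
to show that $\lambda/F$ grows more slowly than any power of $|X|$. This step is related to the interior estimates in \cite{EH,GZ}, and the division of the principal directions into two groups follows \cite{SUW}. The same barrier shows that $\lambda/F$ grows at least like a fixed power unless it is constant.

In Section \ref{sec4} we prove Theorem \ref{thm:B} by perturbing a star-shaped hypersurface with $\sigma_k=0$. Hypersurfaces of this kind are known for $k=1$ and $k=2$ \cite{HS,SS}. Section \ref{sec5}, which is independent of Sections \ref{sec3} and \ref{sec4}, proves Theorem \ref{thm:C}.

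\section{Notations and preliminaries}\label{sec2}

Let $e_1,\ldots,e_n$ be a local orthonormal frame, $h_{ij}$ the second fundamental form, and $h_{ijk}=\nabla_kh_{ij}$, which is totally symmetric. We regard $F$ also as a function of the matrix $h$, with derivatives $\dot F^{ij}$ and $\ddot F$. Set
\[
u=\langle X,\nu\rangle,\quad s=|X|^2,\quad x_i=\langle X,e_i\rangle,\quad
T=\sum_i\df^i,\quad S=\sum_i\df^i\kappa_i^2 .
\]
When $h$ is diagonal, $\dot F^{ij}=\df^i\delta_{ij}$, and for a symmetric matrix $B$
\begin{equation}\label{eq:dd}
\ddot F(B,B)=\sum_{i,j}\ddot f^{ij}B_{ii}B_{jj}+2\sum_{i<j}\frac{\df^i-\df^j}{\kappa_i-\kappa_j}B_{ij}^2 .
\end{equation}
The quotients are understood as limits if $\kappa_i=\kappa_j$. They are nonpositive if $f$ is concave and nonnegative if $f$ is convex. If $f$ is inverse concave and $h>0$, then
\begin{equation}\label{eq:ic}
\ddot F(B,B)+2\sum_{i,j}\frac{\df^i}{\kappa_j}B_{ij}^2\ge0 .
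\end{equation}
See \cite{A07} for these facts. On any admissible hypersurface we have
\begin{gather}
\nabla_iu=h_{ij}x_j,\qquad \nabla_i\nabla_ju=\langle X,\nabla h_{ij}\rangle+h_{ij}-u\,h_{im}h_{mj},\label{eq:u}\\
\dot F^{ij}\nabla_i\nabla_jh_{kl}=\nabla_k\nabla_lF-\ddot F(\nabla_kh,\nabla_lh)-Sh_{kl}+Fh_{km}h_{ml}.\label{eq:simons}
\end{gather}
Define $\LF=\dot F^{ij}\nabla_i\nabla_j-\langle X,\nabla\,\cdot\,\rangle$. On a solution of \eqref{eq:ss}, these formulas and Euler's identity $\sum_i\df^i\kappa_i=F$ give
\begin{equation}\label{eq:basic}
\begin{gathered}
\LF u=(1-S)u,\qquad \LF s=2T-2s,\\
\LF h_{kl}=(1-S)h_{kl}-\ddot F(\nabla_kh,\nabla_lh).
\end{gathered}
\end{equation}

The next lemma is \cite[Lemma 5]{BCD}, stated for an arbitrary tensor.

\begin{lem}\label{lem:bcd}
Let $a$ be a smooth symmetric $2$-tensor. Suppose that a smooth function $\varphi$ touches the largest eigenvalue $\lambda$ of $a$ from above at a point. Diagonalize $a$ there, with eigenvalues $\lambda=\lambda_1=\cdots=\lambda_\mu>\lambda_{\mu+1}\ge\cdots\ge\lambda_n$. Then, at that point and for each $i$,
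\[
\nabla_ia_{kl}=\nabla_i\varphi\,\delta_{kl}\quad(k,l\le\mu),\qquad
\nabla_i\nabla_i\varphi\ge\nabla_i\nabla_ia_{11}+2\sum_{j>\mu}\frac{(\nabla_ia_{1j})^2}{\lambda-\lambda_j}.
\]
\end{lem}

\begin{proof}
The tensor $P=\varphi g-a$ is nonnegative near the point, so its first derivatives vanish on its kernel. Extend the frame by parallel transport along the geodesic in direction $e_i$, with parameter $t$. Differentiate $P(v,v)\ge0$ twice at $t=0$, where $v=e_1-t\sum_{j>\mu}(\nabla_iP_{1j}/P_{jj})e_j$.
\end{proof}

From now until the end of Section \ref{sec3} we work under the hypotheses of Theorem \ref{thm:A}. Put $\varepsilon=1$ if $f$ is concave and $\varepsilon=-1$ otherwise. Let $\lambda$ be the largest eigenvalue of $a=\varepsilon h$, so that $\lambda_j=\varepsilon\kappa_j$. We say that a continuous function $v$ satisfies $\LF v\le v$ \emph{in the viscosity sense} if $\LF\varphi\le\varphi$ at every point where a smooth $\varphi$ touches $v$ from below.

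\begin{lem}\label{lem:lambda}
{\rm(i)} If $\varphi$ touches $\lambda$ from above at a point, then at that point $\nabla_j\varphi=\varepsilon h_{11j}$ for all $j$, and
\begin{equation}\label{eq:lambda}
\LF\varphi\ge(1-S)\varphi+\sum_{j>\mu}\frac{2}{\lambda-\lambda_j}\Big(\df^jh_{11j}^2+\sum_{i\ge2}\df^ih_{1ij}^2\Big).
\end{equation}
{\rm(ii)} If $m$ is a constant and $v=mu-\lambda\ge0$ on an open set, then $\LF v\le v$ there in the viscosity sense.
\end{lem}

\begin{proof}
By Lemma \ref{lem:bcd} and \eqref{eq:basic},
\[
\LF\varphi\ge(1-S)\varphi-\varepsilon\ddot F(\nabla_1h,\nabla_1h)+2\sum_i\sum_{j>\mu}\frac{\df^ih_{1ij}^2}{\lambda-\lambda_j}.
\]
Every term in the expansion \eqref{eq:dd} of $-\varepsilon\ddot F$ is nonnegative. Keeping only the pairs $(1,j)$ with $j>\mu$, we get
\[
-\varepsilon\ddot F(\nabla_1h,\nabla_1h)\ge2\sum_{j>\mu}\frac{\df^j-\df^1}{\lambda-\lambda_j}h_{11j}^2 .
\]
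This proves (i). If $\psi$ touches $v$ from below, then $mu-\psi$ touches $\lambda$ from above. So (i) and \eqref{eq:basic} give $\LF\psi\le(1-S)v\le v$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec3}

Since $X$ is proper, the sets $M_t=\{s\le t\}$ are compact. Fix $s_0\ge2\Lambda+1$ with $M_{s_0}\ne\emptyset$, and define
\[
c_0=\min_{M_{s_0}}u>0,\qquad q=\frac\lambda u,\qquad m(t)=\max_{M_t}q\quad(t\ge s_0).
\]

\subsection{A barrier}

\begin{lem}\label{lem:barrier}
Let $t\ge s_0+4\Lambda$, and let $v\ge0$ be continuous on $M_t$ with $\LF v\le v$ in the viscosity sense on $\{s_0<s<t\}$. If $v\ge c\ge0$ on $M_{s_0}$, then
\[
v\ge\frac{c}{2|X|}\qquad\text{on }\{s_0\le s\le t-4\Lambda\}.
\]
\end{lem}

\begin{proof}
We have $T\le\Lambda$ and $0\le\dot F^{ij}\nabla_is\nabla_js\le4\Lambda s$. Hence for $s\ge s_0$
\[
\LF(s-\Lambda)^{-1/2}\ge(s-\Lambda)^{-3/2}(s-T)\ge(s-\Lambda)^{-1/2}
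\]
and
\[
\LF e^{s/4\Lambda}\le\frac{2\Lambda-s}{4\Lambda}\,e^{s/4\Lambda}\le0 .
\]
Therefore the function
\[
\zeta=(s-\Lambda)^{-1/2}-(t-\Lambda)^{-1/2}e^{(s-t)/4\Lambda}
\]
satisfies $\LF\zeta\ge\zeta$. Moreover $\zeta\le1$ where $s=s_0$, and $\zeta=0$ where $s=t$. A negative minimum of $v-c\zeta$ on $\{s_0\le s\le t\}$ would be interior, and there we would have $c\zeta\le\LF(c\zeta)\le v<c\zeta$. So $v\ge c\zeta$. For $s\le t-4\Lambda$ we have $\zeta\ge(1-e^{-1})(s-\Lambda)^{-1/2}\ge1/(2|X|)$.
\end{proof}

Applying the lemma to $v=u$ and letting $t\to\infty$, we obtain
\begin{equation}\label{eq:ubounds}
\frac{c_0}{2|X|}\le u\le|X|\qquad\text{on }\{s\ge s_0\}.
\end{equation}

\subsection{Estimate of $\lambda/F$}

\begin{prop}\label{prop:growth}
For every $\tau>0$ there is $C$ such that $m(t)\le Ct^\tau$ for $t\ge s_0$.
\end{prop}

\begin{proof}
Fix $\theta\in(0,1/4]$ and put $b=\theta c_0/4$. For large $t$ define
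\[
\beta=\frac bt,\qquad\delta=\frac b{\sqrt t},\qquad\chi(u)=u^{1-\beta}-\delta,\qquad N=\{\theta t\le s\le t\}.
\]
By \eqref{eq:ubounds} we have $c_0/(2\sqrt t)\le u\le\sqrt t$ on $N$. Thus $\delta/u\le\theta/2$ on $N$, and $u^{-\beta}\to1$ uniformly on $N$ as $t\to\infty$. Also $u\chi'-\chi=\delta-\beta u^{1-\beta}$ lies in $[0,\delta]$. So for large $t$ we have, on $N$,
\begin{equation}\label{eq:chi}
\frac u2\le\chi\le2u,\qquad0<\chi'\le2,\qquad\chi''\le-\frac{\beta}{2u},\qquad0\le\frac{u\chi'-\chi}{\chi}\le\theta .
\end{equation}

Consider
\[
Z=\frac{\lambda\,(t-s)^4}{\chi(u)} .
\]
Suppose that $Z$ attains a positive maximum over $N$ at a point $x_0$ with $\theta t<s<t$. Then $\varphi=Z(x_0)\chi(u)(t-s)^{-4}$ touches $\lambda$ from above at $x_0$. At that point put
\[
p=\frac4{t-s},\qquad y_j=\frac{\chi'}{\chi}\kappa_jx_j,\qquad z_j=2px_j,
\]
so that $\nabla_j\log\varphi=y_j+z_j$. By \eqref{eq:basic},
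\[
\frac{\LF\varphi}{\varphi}=\frac{u\chi'}{\chi}(1-S)+2p(T-s)
+\sum_j\df^j\Big(\frac{\chi''}{\chi}\kappa_j^2x_j^2+2y_jz_j+\frac54z_j^2\Big).
\]
Comparing with \eqref{eq:lambda} gives
\begin{equation}\label{eq:main}
0\le\frac{u\chi'-\chi}{\chi}(1-S)+2p(T-s)+\sum_j\df^jI_j,
\end{equation}
where
\[
I_j=\frac{\chi''}{\chi}\kappa_j^2x_j^2+2y_jz_j+\frac54z_j^2-\gamma_j(y_j+z_j)^2 .
\]
Here $\gamma_j=0$ for $j\le\mu$, and $\gamma_j=2\lambda/(\lambda-\lambda_j)>0$ for $j>\mu$.

The first term of \eqref{eq:main} is at most $\theta$, and the second is at most $-ps\le-4\theta$. Hence $I_j>0$ for some $j$. If $|\kappa_j|\le\lambda/2$, then $j>\mu$ and $\gamma_j\ge4/3$, so
\[
I_j\le2y_jz_j+\frac54z_j^2-\frac43(y_j+z_j)^2=-\frac1{12}(4y_j+z_j)^2\le0 .
\]
Thus an index with $I_j>0$ has $q_j:=|\kappa_j|/u>q/2$. For this index, \eqref{eq:chi} gives
\[
0<I_j\le x_j^2\Big(-\frac\beta4q_j^2+16pq_j+5p^2\Big).
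\]
Since $\beta\le1$, this forces $\beta q_j<70p$. So $q\,(t-s)\le560\,t/b$ at $x_0$, and $Z(x_0)\le2t^4\cdot560/b$.

On $\{s=\theta t\}$ we have $Z\le2t^4\max\{m(\theta t),0\}$, and $Z=0$ on $\{s=t\}$. With $\tilde m=\max\{m,560/b\}$, it follows in all cases that $Z\le2t^4\tilde m(\theta t)$ on $N$. At points of $N$ with $s\le t/2$ and $q>0$ we have $q\le32t^{-4}Z$. Therefore
\[
\tilde m(t/2)\le64\,\tilde m(\theta t)\qquad\text{for all large }t .
\]
Iteration gives $\tilde m(t)=O(t^\tau)$ with $\tau=\log64/\log(1/2\theta)$, and this exponent tends to $0$ with $\theta$.
\end{proof}

\begin{prop}\label{prop:const}
The function $q$ is constant.
\end{prop}

\begin{proof}
Let $d(t)=m(t)-m(s_0)$, a nonnegative nondecreasing function. For $t\ge s_0+4\Lambda$, the function $v=m(t)u-\lambda=u\,(m(t)-q)$ is nonnegative on $M_t$, and $v\ge c_0d(t)$ on $M_{s_0}$. Lemmas \ref{lem:lambda} and \ref{lem:barrier}, together with $u\le|X|$, give
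\[
m(t)-q\ge\frac{c_0d(t)}{2|X|u}\ge\frac{c_0}{2t}\,d(t)\qquad\text{on }\{s_0\le s\le t-4\Lambda\}.
\]
Since $c_0\le\sqrt{s_0}<2t$, it follows that
\[
d(t-4\Lambda)\le\Big(1-\frac{c_0}{2t}\Big)d(t).
\]
Apply this at $t_i=s_0+4\Lambda i$. If $d$ were not identically zero, we would get $d(t_i)\ge c\,t_i^{c_0/8\Lambda}$ for some $c>0$ and all large $i$. This contradicts Proposition \ref{prop:growth}.

So $q$ attains its maximum $m_0=m(s_0)$ over $M$. The function $v=m_0u-\lambda$ is nonnegative, vanishes somewhere, and satisfies $\LF v\le v$ in the viscosity sense. By the strong maximum principle, $v\equiv0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
\begin{proof}
We now know that $\lambda=m_0u$ is smooth and that $\LF\lambda=(1-S)\lambda$. Let $E$ be the $\lambda$-eigenspace of $a$. Taking $\varphi=\lambda$ in \eqref{eq:lambda}, with any unit vector of $E$ as $e_1$, we obtain
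\begin{equation}\label{eq:parallel}
(\nabla h)(e,e')=0\qquad\text{for }e\in E,\ e'\in E^\perp .
\end{equation}

Suppose first that $m_0\ne0$. On the open dense set where $\dim E$ is locally constant, \eqref{eq:parallel} says that $E$ is a parallel distribution. The Gauss equation then gives $\lambda\lambda_j=0$ for $j>\mu$. By continuity, $a/\lambda$ is everywhere the orthogonal projection onto $E$. So $E$ is parallel and has constant rank $k\ge1$.

If $k=1$, then $M$ is flat. If $k\ge2$, then $\nabla_j\lambda=\nabla_ja_{11}=\nabla_1a_{1j}=0$ for every $j\ge2$, by Lemma \ref{lem:bcd} and \eqref{eq:parallel}. As $e_1\in E$ is arbitrary, $\lambda$ is constant. Hence $h$ is parallel and $X(M)$ is a round sphere or cylinder \cite{La}. Equation \eqref{eq:ss} determines its position and radius as in (i).

Suppose next that $m_0=0$. By Euler's identity the largest principal curvature is positive, so $\varepsilon=-1$. Thus $f$ is convex and $h\ge0$. If $M$ is not flat, then by Sacksteder's theorem \cite{Sa} it is the boundary of a convex set. Convex speeds are inverse concave, so Theorem \ref{thm:C} with $\alpha=1$ gives (i).

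Finally, let $M$ be flat. By the theorem of Hartman and Nirenberg \cite{HN}, $X(M)=\gamma\times\R^{n-1}$ for a complete plane curve $\gamma$. Its curvature satisfies $r_1^2\kappa=\langle\gamma,\nu\rangle>0$. Differentiation shows that $\kappa\exp(-|\gamma|^2/2r_1^2)$ is constant. Since $r_1^2\kappa\le|\gamma|$, the curve is bounded, and so it is closed by properness. Up to a dilation it is therefore one of the closed curves of Abresch and Langer \cite{AL}, among which only the circle is embedded.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec4}

\subsection{Reduction to a system of ordinary differential equations}
Put $N=n-k$, so that $k\ge N\ge20$, and $C_j=\binom{n-2}{j}$. We look for a hypersurface
\[
M=\{(y,z)\in\R^{n-1}\times\R^2:\ |y|=w(r)\},\qquad r=|z|,\quad w(0)=1,
\]
which solves $\sigma_k=\delta C_ku^k$ for a small $\delta\ge0$. For $\delta>0$, dilation by $(\delta C_k)^{1/2k}$ turns this equation into $\sigma_k=u^k$. Set
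\[
a=\frac{ww'}{r},\qquad b=\frac{ww''}{1+w'^2},\qquad\xi=\frac{rw'}{w},\qquad\eta=1-\xi .
\]
With the normal pointing towards increasing $|y|$, we have
\[
\kappa=\frac{(1,\ldots,1,-a,-b)}{w\sqrt{1+w'^2}},\qquad u=\frac{w\eta}{\sqrt{1+w'^2}},\qquad w'^2=a\xi .
\]
The equation is therefore $C_k-C_{k-1}(a+b)+C_{k-2}ab=\delta C_k(w^2\eta)^k$. Equivalently,
\begin{equation}\label{eq:ode}
Db=a_*\big(1-A-\delta(w^2\eta)^k\big),
\end{equation}
where
\[
a_*=\frac{N-1}{k}<1,\qquad A=\frac a{a_*},\qquad D=1-\frac{k-1}{N}a=1-A+\frac{1+a_*}{N}A .
\]
For $0\le A\le1$ we have $0<D\le1-\frac9{10}A$. Writing a dot for $r\,d/dr$, the definitions give
\begin{equation}\label{eq:axi}
\dot a=b(1+a\xi)-a\eta,\qquad\dot\xi=\xi\eta+\frac{\xi}{a}\,b(1+a\xi),\qquad\dot w=\xi w .
\end{equation}

At $r=0$ we need $b=a$. When $\delta=0$ this reads $1-A=AD$, which has a simple root $A_0\in(1/2,1)$. The root persists for small $\delta$.

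In the variable $r^2$, the unknowns $(w^2,a)$ satisfy $d(w^2)/d(r^2)=a$ and the first equation of \eqref{eq:axi}, with $\xi=ar^2/w^2$. This is an analytic system of Briot--Bouquet type. Since $\partial b/\partial a=-1$ at $r=0$, its characteristic exponents are $0$ and $-1$. Neither is a positive integer, so there is a unique local solution which is analytic in $r^2$ and $\delta$. In particular $M$ is smooth at $r=0$.

For $r>0$ we introduce
\[
P=\frac{1-A}{\eta},\qquad Q=\delta w^{2k}\eta^{k-1},\qquad G=\frac{1+a\xi}{D},\qquad B=\frac{(P-Q)G}{A}.
\]
By \eqref{eq:ode}, $b(1+a\xi)/a=\eta B$. Hence \eqref{eq:axi} becomes
\begin{equation}\label{eq:system}
\begin{aligned}
\dot\eta&=-\xi\eta\,(1+B),\\
\dot P&=A(1-B)+P\xi\,(1+B),\\
\dot Q&=\xi Q\,\big(k+1-(k-1)B\big).
\end{aligned}
\end{equation}
Since $A=1-P\eta$, this is an autonomous system for $(\eta,P,Q)$ in the time $\log r$. It is smooth near the set $\{0\le\eta\le1,\ 0\le P\le1/2\}$. On $\{\eta=0\}$ we have $A=1$ and $G=N$.

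\subsection{The solution with $\delta=0$}

\begin{lem}\label{lem:leaf}
The solution with $\delta=0$ exists for all $r>0$ and has $0<\eta<1$. As $r\to\infty$, it converges to an asymptotically stable equilibrium $(0,P_1,0)$ of \eqref{eq:system}.
\end{lem}

\begin{proof}
Here $Q=0$. For small $r>0$ we have $0<\eta<1$, and $P$ is close to $1-A_0\in(0,1/2)$. On $\{P=0\}$ we have $\dot P=1$. On $\{P=1/2\}$ we have $A=(1+\xi)/2\in[1/2,1]$ and
\[
4A\dot P=2A(4A-1)-G\le2A(4A-1)-\frac{1}{1-\frac9{10}A}.
\]
The right-hand side has the sign of $-(36A^3-49A^2+10A+5)$. The minimum of this cubic on $[1/2,1]$ is attained at $A=(49+\sqrt{1321})/108$ and exceeds $0.06$. So $\dot P<0$ on $\{P=1/2\}$.

It follows that $0<P<1/2$ is preserved. Then $B>0$, so $\dot\xi\ge\xi(1-\xi)$. The solution is therefore global, and $\eta$ decreases to $0$.

On $\{\eta=Q=0\}$ the second equation of \eqref{eq:system} is
\[
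\dot P=NP^2-(N-1)P+1 .
\]
This quadratic has a root $P_1\in(0,1/2)$. It is positive on $[0,P_1)$ and negative on $(P_1,1/2]$. Hence $P\to P_1$. The eigenvalues of the linearization of \eqref{eq:system} at $(0,P_1,0)$ are
\[
-1-NP_1,\qquad2NP_1-(N-1),\qquad k+1-(k-1)NP_1 .
\]
The first two are negative. From $(N-1)P_1=1+NP_1^2$ we get $P_1>1/(N-1)$ and
\[
NP_1=\frac{1+P_1}{1-P_1}>\frac{N}{N-2}>\frac{k+1}{k-1},
\]
so the third is negative as well.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
\begin{proof}
By Lemma \ref{lem:leaf} and continuous dependence, for small $\delta>0$ the solution enters a small neighbourhood of the stable equilibrium and converges to it. The first equation of \eqref{eq:system} keeps $\eta$ positive. Thus $w$ is defined and increasing on $[0,\infty)$, and $M$ is properly embedded with $u>0$ and $\sigma_k>0$. The functions $a$ and $b$ are bounded and $w\ge1$, so the curvature is bounded. Also $w^2/r^2=a/\xi\to a_*$, so $M$ is asymptotic to the cone $|y|^2=a_*|z|^2$.

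At $r=0$ we have $a=b\in(0,a_*)$, so $M$ is not convex. The derivative of $c\mapsto\sigma_k(1,\ldots,1,-c,-c)$ is $-2C_{k-1}(1-\frac{k-1}Nc)$, which is negative on $[0,a_*]$. This function is positive at $c=a(0)$, hence on $[0,a(0)]$. Now $\Gamma_k$ is a connected component of $\{\sigma_k>0\}$ and contains $(1,\ldots,1,0,0)$. Therefore $\kappa\in\Gamma_k$ at $r=0$, and then everywhere on $M$.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec5}

\subsection{A limiting cylinder}
Since $u>0$, the set $K$ contains a ball $B_{r_0}(0)$. Let $\rho(x)=\inf\{t>0:x\in tK\}$ be its gauge, and let $C=\{\rho=0\}$ be its recession cone. On $M$ we have $u=1/|D\rho|$ and $h=D^2\rho|_{D\rho^\perp}/|D\rho|$. With $\theta=1-1/\alpha<1$, equation \eqref{eq:ssa} becomes
\[
\rho\,F\big(D^2\rho|_{D\rho^\perp}\big)=|D\rho|^\theta\qquad\text{on }\{\rho>0\}.
\]
This equation is invariant under translations of $x$.

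For matrices $B\ge0$ put $\bar F(B)=\inf_{t>0}F(B+tI)$. This function is monotone, homogeneous and upper semicontinuous, and it agrees with $F$ where both are defined. Let $\mathcal S$ be the class of convex, positively $1$-homogeneous functions $\omega$ with $0\le\omega\le\rho$ that have the following property: whenever a smooth $\varphi$ touches $\omega$ from above at a point where $\omega>0$, we have there
\begin{equation}\label{eq:sub}
\omega\,\bar F\big(D^2\varphi|_{D\varphi^\perp}\big)\ge|D\varphi|^\theta .
\end{equation}
At such a point $D^2\varphi\ge0$ and $D\varphi\ne0$. Clearly $\rho\in\mathcal S$.

\begin{lem}\label{lem:limit}
There is a linear subspace $E\supset C$ such that $\omega(x)=\inf_{y\in E}\rho(x+y)$ belongs to $\mathcal S$, is not identically zero, and vanishes exactly on $E$.
\end{lem}

\begin{proof}
Choose $R$ with $(f(1,\ldots,1)/R)^\alpha<r_0$. We claim that, for every nonzero $\omega\in\mathcal S$, each closed ball of radius $R$ meets $\{\omega\ge1\}$. If not, translate the ball until it first touches $\{\omega=1\}$, at a point $x$. Its tangent plane at $x$ supports $\{\omega\le1\}\supset B_{r_0}(0)$, and so has distance at least $r_0$ from the origin. The $1$-homogeneous function equal to $1$ on the sphere near $x$ touches $\omega$ from above. For this function \eqref{eq:sub} gives $(f(1,\ldots,1)/R)^\alpha\ge r_0$, a contradiction.

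Let $\omega\in\mathcal S$ be nonzero, with $\omega(e)=0<\omega(-e)$ for some $e$. As $t\to\infty$, the translates $\omega(\cdot+te)$ decrease locally uniformly to $\inf_{t\in\R}\omega(\cdot+te)$. The limit belongs to $\mathcal S$, by the stability of viscosity subsolutions and the upper semicontinuity of $\bar F$. It is nonzero by the claim. It is invariant under a strictly larger subspace of translations than $\omega$.

Start from $\rho$ and repeat this operation. After finitely many steps the zero set is a subspace $E$, and the resulting function has the stated form.
\end{proof}

\subsection{The splitting}
\begin{proof}[Proof of Theorem \ref{thm:C}\,{\rm(i)}]
It suffices to show that $C$ is a subspace. Then $K$ is the product of $C$ and a compact set, and $k\ge1$ because $0\notin\Gamma$. Suppose that $C$ is not a subspace, and let $\omega$ and $E$ be as in Lemma \ref{lem:limit}.

We first show that $\omega<1$ on $K$. For a function $\chi$ on $M$, extended homogeneously of degree $0$, substitute $\varphi=(1+\chi)\rho$ in $\varphi F(D^2\varphi|_{D\varphi^\perp})-|D\varphi|^\theta$. This gives a second order operator on $M$ which is smooth near $\chi=0$ and vanishes at $\chi=0$. Its linearization has principal part $\dot F^{ij}\nabla_i\nabla_j$. By \eqref{eq:sub}, $\omega|_M-1\le0$ is a viscosity subsolution. Hopf's barrier argument, which uses only test functions that are small in $C^2$, shows that $\omega|_M-1$ is either negative or identically zero. In the second case $\omega=\rho$ and $C=E$, which we have excluded.

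Let $E_0=C\cap(-C)$. The cone $C\cap E_0^\perp$ is nontrivial and contains no line. So its span, which lies in $E$, contains a unit vector $e$ such that $\ell=\langle e,\cdot\rangle$ is positive on the nonzero vectors of this cone. Then $\ell$ has compact sublevel sets on $K\cap E_0^\perp$, and $K$, $\omega$, $\ell$ are all invariant under $E_0$. For small $t>0$ we may therefore define
\[
\tau=\max_K\,(\omega-t\ell).
\]
The formula for $\omega$ shows that $\sup_K\omega=1$, so $\tau\to1$ as $t\to0$. On $K\cap\{\ell\ge1\}$ we have $\omega-t\ell\le1-t$. On $K\cap\{\ell\le1\}$ the function $\omega$ stays away from $1$ and $\ell$ is bounded. Hence $\tau\le1-t$ for small $t$.

Let $x$ be a maximum point. For small $t$ we have $\omega(x)=\tau+t\ell(x)>0$. By homogeneity, $x\in M$ and $\tau\rho+t\ell$ touches $\omega$ from above at $x$. Its gradient $p=\tau D\rho(x)+te$ is the gradient of $\omega$ at $x$. Thus $p\perp E$ and
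\[
\tau^2|D\rho(x)|^2=|p|^2+t^2 .
\]
There is $c>0$ with $\omega\ge c\operatorname{dist}(\cdot,E)$. Since $\omega(x)=\langle p,x\rangle$, we get $|p|\ge c$.

As $\omega$ is invariant in the direction $e$, the function
\[
\varphi(y)=(\tau\rho+t\ell)\big(y-\langle y-x,e\rangle e\big)
\]
also touches $\omega$ from above at $x$, with gradient $p$. The eigenvalues of $D^2\varphi|_{p^\perp}$ are $0$ and those of $\tau D^2\rho$ restricted to $\{p,e\}^\perp$, which is a hyperplane in $D\rho^\perp$. By interlacing and $D^2\rho\ge0$, they are termwise at most the eigenvalues of $\tau D^2\rho|_{D\rho^\perp}$. Now \eqref{eq:sub} and $\omega(x)\le1$ yield
\[
|p|^\theta\le\tau F\big(D^2\rho|_{D\rho^\perp}\big)=\tau|D\rho|^\theta=\tau^{1/\alpha}\big(|p|^2+t^2\big)^{\theta/2}.
\]
Consequently $1\le(1-t)^{1/\alpha}(1+t^2/c^2)^{1/2}$, which is false for small $t>0$.
\end{proof}

\subsection{The compact factor}
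\begin{proof}[Proof of Theorem \ref{thm:C}\,{\rm(ii)}]
The hypersurface $M_0=\partial K_0\subset\R^{k+1}$ solves \eqref{eq:ssa} for the speed $f_0=f(\cdot,0,\ldots,0)$. It has a strictly convex point, so the domain of $f_0$ contains the positive cone of $\R^k$. The function $f_0$ satisfies Condition \ref{c1}. It is inverse concave, because its dual function is a pointwise limit of restrictions of the dual function of $f$.

If $k=1$, then $M_0$ is an embedded closed curve with positive curvature. Since $\alpha>1/3$, it is a circle by Andrews' classification \cite{A03}. If $k\ge2$, then by Theorem \ref{thm:GLW} it suffices to show that $M_0$ is strictly convex. This is a constant rank statement in the spirit of \cite{CGM}, and we give the short proof. Below, $F$ refers to $f_0$.

Let $\kappa_1$ be the smallest principal curvature. Suppose that $\varphi$ touches $\kappa_1$ from below at a point of $U=\{\kappa_1>0\}$, and put $B=\nabla_1h$. Lemma \ref{lem:bcd} for $a=-h$ and \eqref{eq:simons} give
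\[
\dot F^{ij}\nabla_i\nabla_j\varphi\le\nabla_1\nabla_1F+F\kappa_1^2-\ddot F(B,B)-2\sum_i\sum_{j>\mu}\frac{\df^i}{\kappa_j}B_{ij}^2 .
\]
The same lemma gives $\nabla h_{11}=\nabla\varphi$, and $B_{ij}=\delta_{1j}\nabla_i\varphi$ for $j\le\mu$.

By $F=u^{1/\alpha}$ and \eqref{eq:u}, the first two terms on the right are at most $C(\varphi+|\nabla\varphi|)$, where $C$ depends only on $M_0$ and $f$. Let $B'$ be obtained from $B$ by replacing the first $\mu$ rows and columns by zero. Then $|B-B'|\le C|\nabla\varphi|$, and $B$ and $\ddot F$ are bounded on $M_0$. Applying \eqref{eq:ic} to $B'$, we see that the last two terms add up to at most $C|\nabla\varphi|$. Therefore
\[
\dot F^{ij}\nabla_i\nabla_j\kappa_1\le C(\kappa_1+|\nabla\kappa_1|)\qquad\text{on }U
\]
in the viscosity sense.

If $U\ne M_0$, choose a small geodesic ball in $U$ whose boundary contains a zero $x_0$ of $\kappa_1$. By Hopf's lemma, $\kappa_1$ grows at least linearly from $x_0$ along the inner normal of the ball. Extend a unit null vector of $h(x_0)$ to a local unit vector field $e$. The smooth nonnegative function $h(e,e)\ge\kappa_1$ vanishes at $x_0$, hence vanishes to second order there. This contradiction shows that $U=M_0$.

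Thus $M_0$ is a round sphere in all cases. Then $u=F^\alpha$ is constant, so its centre is the origin.
\end{proof}

\end{document}
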